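# Sharp Ulam stability for C\*-algebras with arbitrary targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** McKenney and Vignati proved that an ε-\*-homomorphism from a finite-dimensional C\*-algebra into any C\*-algebra is within $K\varepsilon^{1/2}$ of a \*-homomorphism. We prove the optimal bound $K\varepsilon$ and extend it, on compact sets, to all separable nuclear domains. For von Neumann and corona targets the bound holds on the whole unit ball. For arbitrary targets, we show that uniform stability fails for every infinite-dimensional domain. It fails even for approximate automorphisms of the CAR algebra, which settles a perturbation problem for AF algebras.

## 1. Introduction

Let $A_1$ be the closed unit ball of $A$. For a map $f$ on $A$, put $\|f\|_X=\sup_{x\in X}\|f(x)\|$ and $\|f\|=\|f\|_{A_1}$. Following [MV], a map $\phi:A\to B$ between C\*-algebras is an *ε-\*-homomorphism* if $\|\phi\|\le1+\varepsilon$ and
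$$\phi(x+y)-\phi(x)-\phi(y),\quad \phi(\lambda x)-\lambda\phi(x),\quad \phi(xy)-\phi(x)\phi(y),\quad \phi(x^*)-\phi(x)^*$$
have norm at most $\varepsilon$ for all $x,y\in A_1$ and $|\lambda|\le1$. Neither linearity nor continuity is assumed. The algebra $A$ is *Ulam stable* with respect to a class of targets if each such $\phi$ is within $f(\varepsilon)$ of a \*-homomorphism, where the modulus $f(\varepsilon)$ tends to $0$ with $\varepsilon$.

### Previous results

* Farah [F] obtained the modulus $K\varepsilon$ when both algebras are finite-dimensional.
* McKenney and Vignati [MV] obtained $K\varepsilon^{1/2}$ for finite-dimensional domains and arbitrary targets. They obtained $K\varepsilon^{1/4}$ for unital AF domains and von Neumann targets.
* For von Neumann targets, Alekseev, Farah and Thom [AFT] treated abelian and stably finite classifiable domains. Roydor [R] then proved that stability with respect to von Neumann algebras is equivalent to nuclearity. His modulus is $\eta+K\sqrt{\varepsilon+3\eta}$, where $\eta=h(\varepsilon)+O(\varepsilon)$ and $h$ is a modulus for cones from [AFT].
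* Hirshberg, Kirchberg and White [HKW], building on [CSSWW], turned a $\gamma$-near inclusion of a separable nuclear algebra into an embedding, with error $O(\gamma^{1/2})$ on a given finite set.
* Johnson's example [J1] shows that $c_0$ is not Ulam stable with respect to $C([0,1],\mathcal K)$; see [AFT].

### New results

**Theorem A.** *There is an absolute constant $K$ with the following property. Let $A$ be nuclear, let $B$ be any C\*-algebra, let $\varepsilon>0$, and let $\phi:A\to B$ be an ε-\*-homomorphism.*

*(a) If $A$ is separable and $X\subseteq A_1$ is norm compact, there is a \*-homomorphism $\psi:A\to B$ with $\|\phi-\psi\|_X\le K\varepsilon$. Moreover, $\big|\|\psi(x)\|-\|\phi(x)\|\big|\le K\varepsilon$ for all $x\in A_1$.*

*(b) There is a \*-homomorphism $\psi:A\to B$ with $\|\phi-\psi\|\le K\varepsilon$ in each of these cases:*

1. *$A$ is finite-dimensional;*
2. *$B$ is a von Neumann algebra;*
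3. *$A$ is separable, and $B$ is the corona of a σ-unital algebra (for example the Calkin algebra) or a sequence algebra $D_\infty=\ell^\infty(D)/c_0(D)$.*

The map $\lambda\mapsto(1-\varepsilon)\lambda$ on $\mathbb C$ shows that the linear rate is optimal. Cases (b1) and (b2) sharpen [MV] and [R]. A version of (a) with a worse modulus can be deduced from [R] and [HKW], so what is new in (a) is the rate. To my knowledge, the corona case is new even without a rate.

Part (a) also improves [HKW] to the linear order. Suppose $A$ is separable and nuclear, and each $a\in A$ is within $\gamma\|a\|$ of an element of $B$, where $(4K+1)\gamma<1$. Choosing such elements defines a $4\gamma$-\*-homomorphism. Hence $A$ embeds into $B$ with error at most $(4K+1)\gamma$ on any given compact subset of $A_1$.

The next theorem shows that, for arbitrary targets, the compact set in (a) can never be replaced by the unit ball of an infinite-dimensional algebra.

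**Theorem B.** *For every infinite-dimensional C\*-algebra $A$ and every $\varepsilon>0$, there are a C\*-algebra $B$ and an ε-\*-homomorphism $\phi:A\to B$ with $\|\phi\|\le1$ such that*
$$\|\phi-L\|\ge1\quad\text{for every linear map }L:A\to B.$$

**Corollary.** *A C\*-algebra is Ulam stable with respect to all C\*-algebras if and only if it is finite-dimensional. In that case it has modulus $K\varepsilon$.*

McKenney and Vignati record the following open problem, which goes back to Phillips and Raeburn [PR]: must close AF algebras admit an isomorphism uniformly close to the identity? Closeness refers to the Kadison–Kastler distance, that is, the Hausdorff distance between the unit balls. The answer is no, even for UHF algebras.

**Theorem C.** *For every $\varepsilon\in(0,1)$ there are copies $\mathcal A,\mathcal B$ of the CAR algebra $M_{2^\infty}$ on a separable Hilbert space, at Kadison–Kastler distance at most $\varepsilon$, such that*
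$$\sup_{x\in\mathcal A_1}\|L(x)-x\|\ge1-\varepsilon\quad\text{for every linear map }L:\mathcal A\to\mathcal B.$$
*There is also an ε-\*-isomorphism of $M_{2^\infty}$ to itself, in the sense of [MV], at distance at least $1-\varepsilon$ from every linear map.*

Thus both of the equivalent statements in [MV, Corollary 2.6] are false.

## 2. Preliminaries

The symbol $O(\varepsilon)$ denotes a quantity whose norm is at most an absolute constant times $\varepsilon$. In Theorem A we may assume that $\varepsilon$ is smaller than any given absolute constant, since otherwise $\psi=0$ works. We write $A^+$ for $A$ with a new unit adjoined. A *\*-linear* map is a linear map preserving adjoints.

If $\pi$ is a \*-homomorphism, $\gamma\le1$, and $\|\phi(x)-\pi(x)\|\le\gamma\|x\|$ for all $x$, then $\phi$ is a $4\gamma$-\*-homomorphism.

Call $\phi$ an *ε-map* if it is bounded on $A_1$, is complex homogeneous, preserves adjoints, and satisfies
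$$\|\phi(x+y)-\phi(x)-\phi(y)\|\le\varepsilon(\|x\|+\|y\|),\qquad\|\phi(xy)-\phi(x)\phi(y)\|\le\varepsilon\|x\|\|y\|.$$
The C\*-identity gives $\|\phi\|^2\le\|\phi\|+\varepsilon$. Hence $\|\phi\|\le1+\varepsilon$, and
$$\|\phi(x)-\phi(y)\|\le\|x-y\|+4\varepsilon\qquad(x,y\in A_1).\tag{1}$$

Every ε-\*-homomorphism is within $O(\varepsilon)$ of an $O(\varepsilon)$-map. To see this, choose a unit vector $e$ on each complex line, put $\phi_0(\lambda e)=\lambda\phi(e)$, and take
$$x\longmapsto\tfrac12\big(\phi_0(x)+\phi_0(x^*)^*\big).\tag{2}$$
So it suffices to prove Theorem A for ε-maps. An ε-map into a unital algebra extends to a unital $O(\varepsilon)$-map on $A^+$ by $a+\lambda1\mapsto\phi(a)+\lambda1$.

We use these standard facts about a nuclear algebra $A$.

**(N1)** The identity map is a point-norm limit of finite-rank contractions. Every finite subset lies in a separable nuclear subalgebra. If $A$ is separable, \*-homomorphisms from $A$ into quotients have completely positive contractive lifts (Choi–Effros). See [BO].

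**(N2)** If $A$ is separable, $A^{**}$ has an upward directed family of finite-dimensional C\*-subalgebras with weak\*-dense union. Indeed, $A^{**}$ is a product of injective von Neumann algebras with separable preduals, and these are hyperfinite by Connes' theorem [T, Chapter XVI].

**(N3)** (Haagerup [H, Theorem 3.1].) For finite $X\subseteq A^+$ and $\delta>0$, there are finitely many $a_j,b_j\in A^+$ with
$$\sum_j\|a_j\|\|b_j\|\le1,\qquad\Big\|\sum_ja_jb_j-1\Big\|\le\delta,\qquad\Big\|\sum_j(xa_j\otimes b_j-a_j\otimes b_jx)\Big\|\le\delta\quad(x\in X).$$
The last norm is the projective tensor norm.

## 3. Linearization with linear error

The first lemma is a special case of Roydor's [R, Lemma 2.2], whose proof uses expanders and noncommutative Mazur maps. Approximate multiplicativity allows a different, elementary proof.

**Lemma 1.** *If $\phi$ is an ε-map and $\sum t_ix_i$ is a finite convex combination of elements of $A_1$, then $\phi(\sum t_ix_i)=\sum t_i\phi(x_i)+O(\varepsilon)$.*

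*Proof.* We may assume that $\phi$ is unital and $\varepsilon$ is small. Give $\Omega_n=\{0,1\}^n$ the uniform probability. Let $d_n$ be the supremum of $\|\mathbb E\phi(x)\|$ over self-adjoint $x:\Omega_n\to A_1$ with $\mathbb Ex=0$. The sequence $d_n$ is nondecreasing, and $d_1=0$. Put $d=\sup_n d_n$.

For any $y:\Omega_n\to A_1$, splitting $y-\mathbb Ey$ into real and imaginary parts gives
$$\|\mathbb E\phi(y)-\phi(\mathbb Ey)\|\le4d_n+O(\varepsilon).\tag{3}$$
On $\Omega_n\times\Omega_n$, write $x=x'+(x-x')$, where $x'$ is the average over the second coordinate. This gives
$$d_{2n}\le3d_n+3\varepsilon.\tag{4}$$

*Step 1: $d\le1/100$.* Otherwise, let $n$ be the least power of two with $d_n>1/100$. By (4), $d_{2n}\le0.09+12\varepsilon$. Put $k=10^6$. For small $\varepsilon$, (4) also forces $2^n\ge k$.

Choose $x$ as above such that $b=\mathbb E\phi(x)$ has norm greater than $1/100$, and put $\lambda=\pi/\|b\|<315$. Since $b$ is self-adjoint, $\|e^{i\lambda b}-1\|=2$.

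Identify $\Omega_n$ with a finite field and choose distinct elements $\alpha_1,\dots,\alpha_k$. The functions $x_j(s,t)=x(s+\alpha_jt)$ on $\Omega_{2n}$ are pairwise independent copies of $x$. Put $u=\frac1k\sum x_j$ and $v=\frac1k\sum\phi(x_j)$. Then
$$\mathbb Eu^2\le1/k,\qquad\mathbb E(v-b)^2\le(1+\varepsilon)^2/k.$$
Apply the identity
$$e^{i\lambda v}-e^{i\lambda b}=i\int_0^\lambda e^{isv}(v-b)e^{i(\lambda-s)b}\,ds$$
to a unit vector in a faithful representation, and use Cauchy–Schwarz. This gives $\|\mathbb Ee^{i\lambda v}-e^{i\lambda b}\|\le0.315(1+\varepsilon)$. In the same way, $\|\mathbb Ee^{i\lambda u}-1\|\le0.315$.

We have $\|\phi(\sum_{m\ge0} c_m)-\sum\phi(c_m)\|\le\varepsilon\sum(m+1)\|c_m\|$ and $\|\phi(u^m)-\phi(u)^m\|\le m2^m\varepsilon$. As $k$ and $\lambda$ are bounded by absolute constants, the exponential series gives $\phi(e^{i\lambda u})=e^{i\lambda v}+O(\varepsilon)$. Now (1) and (3) yield
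$$2=\|e^{i\lambda b}-1\|\le0.63+4d_{2n}+O(\varepsilon)\le0.99+O(\varepsilon),$$
a contradiction.

*Step 2: $d=O(\varepsilon)$.* Take any $n$ and any $x$ as in the definition of $d_n$, and put $b=\mathbb E\phi(x)$. Take independent copies $x_1,\dots,x_{400}$ of $x$, and let $y=\prod_j(1+ix_j/20)$. Then $\|y\|\le2$ pointwise, $\mathbb Ey=1$, and $\mathbb E\phi(y)=(1+ib/20)^{400}+O(\varepsilon)$. By (3),
$$\|(1+ib/20)^{400}-1\|\le8d+O(\varepsilon).$$
By Step 1, $r=20\|b\|\le1/5$. So the left side is at least $r-(e^r-1-r)\ge10\|b\|$. Thus $10d\le8d+O(\varepsilon)$.

Now (3) proves the lemma for dyadic weights, and (1) extends it to all weights. ∎

**Lemma 2.** *An ε-map $\phi$ from a finite-dimensional C\*-algebra $F$ into a unital C\*-algebra $M$ is within $O(\varepsilon)$ of a linear map.*

*Proof.* As in [F, MV, AFT], we pass through the unitary group. Assume that $\phi$ is unital and $\varepsilon$ is small. By (1) and a partition of unity, $\phi|_{U(F)}$ is within $O(\varepsilon)$ of a continuous map $\rho_0$. This map has multiplicative defect $O(\varepsilon)$, and $\|\rho_0(u)^{-1}\|\le2$ for all $u$.

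We use the Kazhdan-type averaging of [MV, Proposition 1.8]. Suppose $\rho$ has defect at most $\eta<\kappa^{-2}$ and inverses bounded by $\kappa$. Then $u\mapsto\int\rho(v)^{-1}\rho(vu)\,dv$ is within $\kappa\eta$ of $\rho$, has defect at most $2\kappa^2\eta^2$, and has inverses bounded by $\kappa/(1-\kappa^2\eta)$. This operation preserves continuity. The iterates of $\rho_0$ therefore converge uniformly to a continuous homomorphism $\rho:U(F)\to GL(M)$ within $O(\varepsilon)$ of $\phi$.

The derivative of $\rho$ gives a linear map $L:F\to M$ with $\rho(e^{ih})=e^{iL(h)}$ for self-adjoint $h$.

Let $p\in F$ be a projection. The Fourier coefficients $Q_k$ of the circle representation $t\mapsto\rho(e^{itp})$ are idempotents, and
$$\rho(e^{itp})=\phi(1-p)+e^{it}\phi(p)+O(\varepsilon).$$
For $k\ne0,1$ this gives $\|Q_k\|<1$, so $Q_k=0$. Hence $L(p)=Q_1=\phi(p)+O(\varepsilon)$.

Positive contractions in $F$ are convex combinations of projections. By Lemma 1, $L-\phi$ is $O(\varepsilon)$ on them, and hence on $F_1$. ∎

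**Proposition 3.** *An ε-map $\phi$ from a nuclear algebra $A$ into a von Neumann algebra $M$ is within $O(\varepsilon)$ of a linear map.*

*Proof.* We may assume that $A$ is separable. Indeed, by (N1), the general case follows by taking a point-weak\* ultralimit of linear approximants on separable nuclear subalgebras.

We first extend $\phi$ to the bidual. Let $G\subseteq(A^{**})_1\times M$ be the weak\* closure of the graph of $\phi|_{A_1}$. It is compact and projects onto $(A^{**})_1$. It is invariant under adjoints and under scalars of modulus at most one. We claim:

(i) If $(x,b)\in G$ and $x\in A$, then $b=\phi(x)+O(\varepsilon)$.

(ii) If $(x,b),(y,c)\in G$, then $G$ contains points $\big(\frac{x+y}2,\frac{b+c}2+O(\varepsilon)\big)$ and $(xy,\,bc+O(\varepsilon))$.

For (i), let $(x_i,\phi(x_i))\to(x,b)$. Then $x_i\to x$ weakly in $A$. By Mazur's theorem, convex combinations from arbitrarily late tails converge to $x$ in norm. The corresponding combinations of the $\phi(x_i)$ converge weak\* to $b$. Now apply Lemma 1 and (1).

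For (ii), take nets in the graph converging to the two points. Pass to cluster points first in one variable and then in the other, using the separate weak\* continuity of multiplication.

If $(x,b),(x,b')\in G$, apply (ii) to $(x,b)$ and $(-x,-b')$, and then apply (i) at $0$. This gives $b-b'=O(\varepsilon)$. Consequently, the recipe (2), applied to any selection from $G$, gives a map $\tilde\phi:A^{**}\to M$ with
$$b=\tilde\phi(x)+O(\varepsilon)\quad\text{for all }(x,b)\in G.\tag{5}$$
By (ii), $\tilde\phi$ is an $O(\varepsilon)$-map.

Let $C_0\subseteq A^{**}$ be the directed union from (N2), and let $C$ be its norm closure. Apply Lemma 2 to $\tilde\phi$ on each finite-dimensional subalgebra in the family, and take a point-weak\* ultralimit. We obtain a bounded linear map $L_0:C\to M$ that is within $O(\varepsilon)$ of $\tilde\phi$ on the unit ball of $C_0$. Let $\bar L:C^{**}\to M$ be its weak\*-continuous extension.

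The inclusion of $C$ extends to a normal surjective \*-homomorphism $C^{**}\to A^{**}$. Its kernel is a direct summand, so it has a \*-homomorphic right inverse $\sigma$. Put $L=\bar L\sigma|_A$.

For $x\in A_1$, choose contractions $c_i\in C_0$ converging weak\* to $\sigma(x)$ in $C^{**}$. Then $c_i\to x$ weak\* in $A^{**}$, and $L_0(c_i)\to L(x)$ weak\*. Choose $b_i$ with $(c_i,b_i)\in G$. By (5), $b_i=L_0(c_i)+O(\varepsilon)$. A cluster point gives $(x,b)\in G$ with $b=L(x)+O(\varepsilon)$. By (i), $L(x)=\phi(x)+O(\varepsilon)$. ∎

**Corollary 4.** *Let $A$ be nuclear and let $\phi:A\to B$ be an ε-map into any C\*-algebra, with $\varepsilon$ small. For each finite $X\subseteq A_1$ there is a \*-linear map $T:A\to B$ with $\|T\|\le2$ and $\|T-\phi\|_X=O(\varepsilon)$.*

*Proof.* Assume $X=X^*$. Proposition 3 gives a linear map $L:A\to B^{**}$ with $\|L-\phi\|=O(\varepsilon)$, so $\|L\|\le2$. Choose a finite-rank contraction $P$ on $A$ with $\|P-\mathrm{id}\|_X\le\varepsilon$, and put $W=P(A)$.

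By local reflexivity, in the form $\mathcal L(W,B)^{**}=\mathcal L(W,B^{**})$, the map $L|_W$ is a point-weak\* limit of linear maps $S:W\to B$ of norm at most $2$. So the convex set
$$\{(SPx-\phi(x))_{x\in X}:\|S\|\le2\}\subseteq\ell^\infty(X,B)$$
has a point of norm $O(\varepsilon)$ in its weak\* closure in the bidual. By Hahn–Banach, the set itself contains a point of norm $O(\varepsilon)$. For the corresponding $S$, take $T(x)=\frac12\big(SP(x)+SP(x^*)^*\big)$. ∎

## 4. Proof of Theorem A

We use Johnson's Newton iteration [J2]. Each step only requires solving affine inequalities, which can be done in coronas as well as in von Neumann algebras.

In case (b2), put $Q=A$. In case (b3), let $Q$ be a countable dense $\mathbb Q(i)$-\*-subalgebra of $A$. An *affine condition* on a map $S:A\to B$ is an inequality
$$\Big\|c+\sum_{i=1}^nb_iS(x_i)b_i'\Big\|\le r,\qquad x_i\in Q,\quad c\in B,\quad b_i,b_i'\in B^+.$$

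**Lemma 5.** *In cases (b2) and (b3), consider a family of affine conditions, countable in case (b3). If each finite subfamily is satisfied by a \*-linear map of norm at most $R$, then so is the whole family.*

*Proof.* In case (b2), use point-weak\* compactness.

In case (b3), regard the values $S(x)$, $x\in Q$, as unknowns. Add the countably many conditions expressing $\mathbb Q(i)$-linearity, $S(x^*)=S(x)^*$, and $\|S(x)\|\le R\|x\|$. We obtain a countable, finitely solvable system of norm inequalities for \*-polynomials of degree one in bounded unknowns.

In the corona of a σ-unital algebra every such system is solvable. This is the countable degree-1 saturation theorem of Farah and Hart [FH].

In $D_\infty$, choose representing sequences for a solution of the first $m$ inequalities. They satisfy these inequalities up to $1/m$ in all coordinates $n\ge n_m$, and we may take $n_m$ strictly increasing. Using the $m$th solution on the coordinates $[n_m,n_{m+1})$ solves the whole system.

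Finally, extend $S$ from $Q$ to $A$ by continuity. ∎

**Lemma 6.** *Let $A$ be nuclear and let $T:A\to B$ be bounded and \*-linear. Suppose that the bilinear map $\Delta(x,y)=T(xy)-T(x)T(y)$ has norm at most $\eta\in(0,1]$. For each finite $X\subseteq A_1$ there is a \*-linear map $S:A\to B$ with $\|S\|=O(\eta)$ and*
$$T(x)S(y)-S(xy)+S(x)T(y)=\Delta(x,y)+O(\eta^2)\qquad(x,y\in X).\tag{6}$$

*Proof.* Since $T$ is an η-map, $\|T\|\le2$. Extend it unitally to $A^+\to B^+$. The extended $\Delta$ still takes values in $B$ and has norm $O(\eta)$. Direct expansion gives
$$\Delta(b,x)T(y)-\Delta(b,xy)=T(b)\Delta(x,y)-\Delta(bx,y).$$
Assume $X=X^*$. Apply (N3) with $\delta=\eta$, and put $S_0(x)=\sum_jT(a_j)\Delta(b_j,x)\in B$. For $S_0$, the left side of (6) equals
$$\sum_jT(a_j)T(b_j)\Delta(x,y)+\sum_j\big[T(x)T(a_j)\Delta(b_j,y)-T(a_j)\Delta(b_jx,y)\big].$$
The first sum is $\Delta(x,y)+O(\eta^2)$, since $\sum T(a_j)T(b_j)=1+O(\eta)$.

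In the second sum, replacing $T(x)T(a_j)$ by $T(xa_j)$ costs $O(\eta^2)$. What remains is the image of $\sum(xa_j\otimes b_j-a_j\otimes b_jx)$ under $a\otimes b\mapsto T(a)\Delta(b,y)$. This is also $O(\eta^2)$.

So $S_0$ satisfies (6). Taking adjoints shows that $x\mapsto S_0(x^*)^*$ does too. Let $S$ be the average of these two maps. ∎

**Proof of (b2) and (b3).** Corollary 4 and Lemma 5 give a bounded \*-linear map $T_0$ with $\|T_0-\phi\|_{Q\cap A_1}=O(\varepsilon)$. By (1), $\|T_0-\phi\|=O(\varepsilon)$. So $T_0$ has multiplicative defect $\eta_0=O(\varepsilon)$.

Suppose $T_n$ has defect $\eta_n\in(0,1]$. Lemmas 5 and 6 give a \*-linear map $S_n$ of norm $O(\eta_n)$ satisfying (6) on $Q\cap A_1$, and hence on $A_1$. Then $T_{n+1}=T_n+S_n$ has defect $\eta_{n+1}=O(\eta_n^2)$.

For small $\varepsilon$ this gives $\eta_{n+1}\le\eta_n/2$. So the process stops at, or converges in norm to, a \*-homomorphism within $O(\varepsilon)$ of $\phi$. ∎

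**Proof of (a) and (b1).** We use an intertwining argument of the kind in [CSSWW]. Apply (b3) to $\phi:A\to B\subseteq B_\infty$, and lift the resulting \*-homomorphism by (N1). We obtain asymptotically multiplicative completely positive contractions $\psi_n:A\to B$ with
$$\limsup_n\|\psi_n(x)-\phi(x)\|=O(\varepsilon)\qquad(x\in A_1).\tag{7}$$
Extend them to unital completely positive maps $A^+\to B^+$.

*Claim.* Let $Y\subseteq A_1$ be finite and let $\delta>0$. For all sufficiently large $m,n$, there is a unitary $u\in B^+$ with $\|\operatorname{Ad}u\circ\psi_n-\psi_m\|_Y\le\delta$.

Apply (N3) to $Y\cup Y^*$ with a small tolerance $\delta'$, and put $w=\sum_j\psi_m(a_j)\psi_n(b_j)$. Then $\|w\|\le1$. For large $m,n$, (7) and asymptotic multiplicativity give
$$\|w-1\|\le O(\varepsilon)+2\delta'\le\tfrac12,\qquad\|\psi_m(y)w-w\psi_n(y)\|\le2\delta'\quad(y\in Y\cup Y^*).$$
Hence $\|[w^*w,\psi_n(y)]\|\le4\delta'$ and $\|1-w^*w\|\le3/4$. The binomial series shows that $(w^*w)^{-1/2}$ commutes with $\psi_n(y)$ up to $O(\delta')$. So $u=w(w^*w)^{-1/2}$ proves the claim.

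Choose increasing finite sets $Y_k$ with dense union in $A_1$, such that $Y_1$ contains an ε-net of $X$. By (7) and the claim, there are $n_1<n_2<\cdots$ and unitaries $u_k\in B^+$ with
$$\|\psi_{n_1}-\phi\|_{Y_1}=O(\varepsilon),\qquad\|\operatorname{Ad}u_k\circ\psi_{n_{k+1}}-\psi_{n_k}\|_{Y_k}\le2^{-k}\varepsilon.$$
The contractions $\operatorname{Ad}(u_1\cdots u_{k-1})\circ\psi_{n_k}$ converge pointwise on $A$ to a \*-homomorphism $\psi:A\to B$. It is within $O(\varepsilon)$ of $\phi$ on $Y_1$, and hence on $X$ by (1). Since $\|\psi(x)\|=\lim_k\|\psi_{n_k}(x)\|$, (7) gives the assertion about norms.

This proves (a). For (b1), take $X=A_1$. ∎

## 5. Proof of Theorem B

We rotate a representation by small steps along a tree. Each step almost fixes a prescribed finite set, so a nonlinear map can follow the rotations continuously. A linear map cannot. A related linear phenomenon underlies the nontrivial twisted sums of $C(\omega^\omega)$ and $c_0$ in [CCKY].

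Since $A$ is infinite-dimensional, it contains pairwise orthogonal positive elements $a_1,a_2,\dots$ of norm one. They span a copy of $c_0$, so $a_j\to0$ weakly. Choose states $\omega_j$ on $A^+$ with $\omega_j(a_j)=1$. Let $\omega_0=\lim_{\mathcal U}\omega_j$ be their weak\* limit along a free ultrafilter.

Let $\rho$ be the direct sum of the GNS representations, acting on $H=\bigoplus_{j\ge0}H_j$, and let $\xi_j\in H_j$ be the cyclic vectors. For $i\ge1$ we have
$$\rho(a_i)\xi_i=\xi_i,\qquad\rho(a_i)\xi_j=0\quad(j\ge0,\ j\ne i).\tag{8}$$
Fix $0<\theta\le\min(\varepsilon,1)/12$.

**Lemma 7.** *Let $F\subseteq A$ be finite and let $\delta>0$. For infinitely many $j$ there is a unitary $R$ on $H$ such that $\|R-1\|\le\theta$, $\|[R,\rho(a)]\|\le\delta$ for $a\in F$, and*
$$R\xi_0=\cos\theta\,\xi_0+\sin\theta\,\xi_j,\qquad R\xi_i=\xi_i\quad(i\ne0,j).$$

*Proof.* Assume $F=F^*$. Consider the projections onto those finite-dimensional subspaces of $\rho(A^+)\xi_0$ that contain $\xi_0$. They form an approximate unit for $\mathcal K(H_0)$, and their convex hull contains a quasicentral approximate unit [A]. So there is a finite-rank positive contraction $e$, with range in $\rho(A^+)\xi_0$, such that $e\xi_0=\xi_0$ and $\|[e,\rho(a)]\|<\delta/2$ for $a\in F$.

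Let $W$ be the span of $eH_0$ and $\rho(F)eH_0$. Choose an orthonormal basis $\rho(c_1)\xi_0,\dots,\rho(c_m)\xi_0$ of $W$ with $c_1=1$. The vectors $\rho(c_i)\xi_j$ become orthonormal as $j\to\mathcal U$. For $\mathcal U$-almost all $j$, Gram–Schmidt therefore gives isometries $V_j:W\to H_j$ with $V_j\xi_0=\xi_j$ and
$$\lim_{\mathcal U}\|V_j\rho(c)\xi_0-\rho(c)\xi_j\|=0$$
for $c=c_1,\dots,c_m$. The same limit holds whenever $\rho(c)\xi_0\in W$, because $\rho(c')\xi_0=0$ implies $\lim_{\mathcal U}\|\rho(c')\xi_j\|=0$.

Extend $V_j$ by zero to $H$ and put $T=V_je$. For $a\in F$,
$$[T,\rho(a)]=V_j[e,\rho(a)]+(V_j\rho(a)-\rho(a)V_j)e.$$
The last term tends to $0$ along $\mathcal U$. So $\|[T,\rho(a)]\|\le\delta/2$ for $\mathcal U$-almost all $j$.

The contraction $T$ maps $H_0$ into $H_j$, vanishes on $H_0^\perp$, and sends $\xi_0$ to $\xi_j$. Hence $T^*\xi_j=\xi_0$ and $\|T-T^*\|\le1$. Take $R=\exp(\theta(T-T^*))$. ∎

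**The target.** Let $\mathcal T$ be the set of finite sequences $t=((R_1,F_1),\dots,(R_r,F_r))$, $r\ge0$, of the following kind. The sets $\emptyset=F_0\subseteq F_1\subseteq\dots\subseteq F_r\subseteq A$ are finite, and the $R_k$ are unitaries on $H$ with
$$\|R_k-1\|\le\theta,\qquad\|[R_k,\rho(a)]\|\le2^{-k}\theta\|a\|\quad(a\in F_{k-1}).$$
Write $t|k$ for the initial segment of length $k$. Put $U_t=R_r\cdots R_1$ and $\pi_t(a)=U_t^*\rho(a)U_t$.

Let $B$ consist of the bounded functions $f:\mathcal T\to\mathcal B(H)$ such that
$$\lim_F\|f(t^\frown(R,F))-f(t)\|=0\tag{9}$$
for every $t$ and every $R$ allowed as the next unitary. The limit is over the finite subsets $F\supseteq F_r$ of $A$, directed by inclusion. Then $B$ is a C\*-subalgebra of $\ell^\infty(\mathcal T,\mathcal B(H))$.

**The map.** Define $\phi(a)(t)=\pi_{t|k}(a)$, where $k\in\{0,\dots,r\}$ is the largest index with $a\notin F_k$. Clearly $\|\phi(a)\|\le\|a\|$. If $a\in F$, then $\phi(a)(t^\frown(R,F))=\phi(a)(t)$. So $\phi(a)\in B$.

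We have $\|\pi_{t|l}(a)-\pi_{t|(l-1)}(a)\|=\|[R_l,\rho(a)]\|$. For $l=k+1$ this is at most $2\theta\|a\|$. For $l\ge k+2$ it is at most $2^{-l}\theta\|a\|$, since $a\in F_{l-1}$. Therefore
$$\|\phi(a)(t)-\pi_t(a)\|\le3\theta\|a\|.$$
As $a\mapsto(\pi_t(a))_t$ is a \*-homomorphism, $\phi$ is an ε-\*-homomorphism.

**The obstruction.** Let $L:A\to B$ be linear. We may assume that it is bounded, since otherwise $\|\phi-L\|=\infty$. Put $\ell_t(a)=\langle L(a)(t)\xi_0,\xi_0\rangle$, and fix $\delta\in(0,1)$.

We construct $t_r\in\mathcal T$ of length $r$ and $j_1<j_2<\cdots$ such that, with $b_r=a_{j_1}+\dots+a_{j_r}$,
$$|\ell_{t_r}(b_r)|<\delta,\qquad U_{t_r}\xi_0=\cos^r\theta\,\xi_0+\sum_{k=1}^r\cos^{k-1}\theta\,\sin\theta\,\xi_{j_k}.$$
Start with the empty sequence and $b_0=0$. Given $t_r$, we have $|\ell_{t_r}(b_r+a_j)|<\delta$ for all large $j$, because $a_j\to0$ weakly. Lemma 7 provides such a $j=j_{r+1}$, larger than the earlier indices, together with an allowed rotation $R$. By (9), the strict inequality persists at $t_{r+1}=t_r^\frown(R,F)$ for a sufficiently large $F$. This completes the induction.

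For $r\ge1$ we have $\|b_r\|=1$, and (8) gives $\langle\pi_{t_r}(b_r)\xi_0,\xi_0\rangle=1-\cos^{2r}\theta$. Choose $\lambda\in(1-\delta,1)$ with $\lambda b_r\notin F_r$. Then $\phi(\lambda b_r)(t_r)=\lambda\pi_{t_r}(b_r)$, so
$$\|\phi-L\|\ge(1-\delta)(1-\cos^{2r}\theta)-\delta.$$
Letting $r\to\infty$ and then $\delta\to0$ proves Theorem B. ∎

## 6. Proof of Theorem C

Put $\theta=\varepsilon/16$, and choose $N$ with $\cos^{2N}\theta\le\varepsilon/2$. We first carry out a two-sided version of Section 5 over an interval. We then make the algebras simple.

### Step 1. A function of small oscillation

For $s\subseteq\mathbb N=\{1,2,\dots\}$ with $|s|\le N$, put $z_s=\sum_{n\in s}3^{-n}$. These points form a compact set $Z$. Let $I=[0,\max Z]$.

Fix $\nu:\mathbb N\to\mathbb N$ taking every value infinitely often. Let $e_j$ be the coordinate vectors of $\mathbb R^{\mathbb N}$. For $s=\{n_1<\dots<n_r\}$, put $n_0=0$ and
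$$g(z_s)=\sum_{k=1}^re_{n_{k-1}+\nu(n_k)}.$$
Extend $g$ to $I$ affinely across each gap of $Z$. With the convention $\max\emptyset=0$, it has two properties.

**(G1)** For all $x\in I$ and $m\in\mathbb N$, $\ \limsup_{y\to x}\sum_{j\le m}|g_j(y)-g_j(x)|\le1$.

**(G2)** If $|s|<N$ and $j>\max s$, then $z_s$ is a limit of points $z_t$ with $|t|=|s|+1$ and $g(z_t)=g(z_s)+e_j$.

For (G2), take $t=s\cup\{n\}$ with $n\to\infty$ and $\nu(n)=j-\max s$.

Property (G1) is clear for $x\notin Z$. If $z_t$ is sufficiently close to $x=z_s$, then $t$ is obtained from $s$ by adding elements larger than both $m$ and $\max s$. Only the first added element can contribute to a coordinate $j\le m$. This proves (G1) for $y\in Z$. Now let $y\notin Z$ approach $x$ from one side. Either $g$ is affine on a one-sided neighbourhood of $x$, or both endpoints of the gap containing $y$ tend to $x$. In the second case (G1) follows by convexity.

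### Step 2. Close algebras over the interval

Let $D=\bigotimes_{j\ge1}M_2$ and $D_m=\bigotimes_{j\le m}M_2$. Let $r(t)\in M_2$ be the rotation through the angle $t$. For $v\in\mathbb R^{\mathbb N}$, put
$$\beta_v=\bigotimes_j\operatorname{Ad}r(\theta v_j).$$
For a unital C\*-algebra $C$, we also write $\beta_v$ for $\beta_v\otimes\mathrm{id}$ on $D\otimes C$. Then
$$\|\beta_v(d)-\beta_w(d)\|\le2\theta\|d\|\sum_{j\le m}|v_j-w_j|\qquad(d\in D_m\otimes C).\tag{10}$$
Define an automorphism $\beta$ of $\ell^\infty(I,D\otimes C)$ by $(\beta f)(x)=\beta_{g(x)}(f(x))$.

Let $f\in C(I,D\otimes C)$ be a contraction, and put $h=\beta^{\pm1}f$. Approximate $f(x)$ by contractions in the algebras $D_m\otimes C$. Then (10) and (G1) give
$$\limsup_{y\to x}\|h(y)-h(x)\|\le2\theta\qquad(x\in I).$$
A partition of unity now gives a continuous contraction $\sum_i\chi_i(\cdot)h(x_i)$ within $3\theta$ of $h$. Using both signs, we obtain
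$$d_{KK}\big(C(I,D\otimes C),\ \beta(C(I,D\otimes C))\big)\le3\theta.\tag{11}$$

### Step 3. The linear obstruction

Regard $D$ as the constant functions on $I$. We claim that every linear map $L:D\to C(I,D)$ satisfies
$$\sup_{d\in D,\ \|d\|\le1}\|L(d)-\beta(d)\|\ge1-\cos^{2N}\theta.\tag{12}$$

We may assume that $L$ is bounded. Let $p_j$ be the matrix unit $e_{11}$ in the $j$th factor, and let $\omega$ be the product state with $\omega(p_j)=1$ for all $j$. The projections $a_j=p_1\cdots p_{j-1}(1-p_j)$ are pairwise orthogonal, so they tend weakly to zero. Put $\ell_x(d)=\omega(L(d)(x))$, and fix $\delta>0$.

We find sets $s_r$ of size $r\le N$ and indices $j_1<\dots<j_N$ with
$$g(z_{s_r})=e_{j_1}+\dots+e_{j_r},\qquad|\ell_{z_{s_r}}(a_{j_1}+\dots+a_{j_r})|<\delta.$$
Start with $s_0=\emptyset$. Given $s_r$, choose $j_{r+1}$ larger than the earlier indices and than $\max s_r$, and so large that adding $a_{j_{r+1}}$ preserves the inequality at $z_{s_r}$. Then use (G2) and the continuity of $x\mapsto\ell_x(d)$ to choose $s_{r+1}$.

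For the projection $b=a_{j_1}+\dots+a_{j_N}$ and $x=z_{s_N}$, we have $|\ell_x(b)|<\delta$, whereas
$$\omega(\beta_{g(x)}(b))=\sum_{k=1}^N\cos^{2(k-1)}\theta\,\sin^2\theta=1-\cos^{2N}\theta.$$
This proves (12).

### Step 4. Passing to inductive limits

We use point-evaluation embeddings in the style of Goodearl [G]. Put
$$D^{(1)}=D,\qquad D^{(n+1)}=D^{(n)}\otimes D^{(n)}\otimes M_2.$$
Let $\beta$ act only on the leftmost copy of $D$. Define
$$E^{(n)}=\ell^\infty(I,D^{(n)}),\qquad B^{(n)}=C(I,D^{(n)}),\qquad A^{(n)}=\beta(B^{(n)}).$$
Choose a sequence $(x_n)$ all of whose tails are dense in $I$. Define unital embeddings $\iota_n:E^{(n)}\to E^{(n+1)}$ by
$$\iota_n(f)(x)=\operatorname{diag}\big(f(x)\otimes1,\ 1\otimes f(x_n)\big).$$
Clearly $\iota_n(B^{(n)})\subseteq B^{(n+1)}$. Also $\iota_n(A^{(n)})\subseteq A^{(n+1)}$, since
$$(\beta^{-1}\iota_n\beta)(f)(x)=\operatorname{diag}\big(f(x)\otimes1,\ 1\otimes\beta_{g(x_n)}(f(x_n))\big).\tag{13}$$

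Let $\mathcal A,\mathcal B\subseteq E=\varinjlim E^{(n)}$ be the resulting limits. Represent the separable algebra they generate faithfully on a separable Hilbert space. By (11), $d_{KK}(\mathcal A,\mathcal B)\le3\theta$.

Taking the upper left corner and applying $\mathrm{id}\otimes\tau$ pointwise, where $\tau$ is the trace, gives a contractive left inverse of $\iota_n$. It maps $B^{(n+1)}$ into $B^{(n)}$. These maps induce a contractive projection $P:E\to E^{(1)}$ with $P(\mathcal B)\subseteq B^{(1)}$.

Given a linear map $L:\mathcal A\to\mathcal B$, apply (12) to $d\mapsto PL(\beta(d))$. This gives
$$\sup_{x\in\mathcal A_1}\|L(x)-x\|\ge1-\varepsilon/2.\tag{14}$$

### Step 5. Both limits are the CAR algebra

By (13), each limit has building blocks $C(I,D^{(n)})$ and connecting maps
$$f\longmapsto\operatorname{diag}\big(f\otimes1,\ 1\otimes\gamma_n(f(x_n))\big),$$
where $\gamma_n$ is either the identity or $\beta_{g(x_n)}$. Such a limit has the following properties.

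* **It is an inductive limit of interval algebras.** Define matrix algebras $D_m^{(n)}$ by the same recursion as $D^{(n)}$, starting from $D_m$. They are invariant under $\gamma_n$. So the algebras $C(I,D_n^{(n)})$ increase and have dense union.
* **It is simple.** If $f$ is nonzero at stage $n$, its image at some stage $m\ge n$ is nonzero at $x_m$. Its next image vanishes nowhere, and is therefore full.
* **It has a unique tracial state.** Tracial states on a building block have the form $f\mapsto\int\tau(f(x))\,d\mu(x)$. Each connecting map halves the diameter of the range of $x\mapsto\tau(f(x))$.
* **Its ordered $K_0$-group is $\mathbb Z[1/2]$, with $[1]=1$.** This holds for each building block, and the connecting maps are unital.

By Elliott's theorem [E], simple unital inductive limits of interval algebras are classified by their ordered $K_0$-group with unit, their trace simplex, and the pairing between the two. Hence $\mathcal A\cong\mathcal B\cong M_{2^\infty}$. Together with (14), this proves the first assertion.

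Finally, for each $x\in\mathcal A$ choose $\phi(x)\in\mathcal B$ with $\|\phi(x)-x\|\le4\theta\|x\|$. Then $\phi$ is an ε-\*-homomorphism. It changes the norm of a unit vector by at most $4\theta$, and every element of $\mathcal B_1$ is within $8\theta$ of its range. So it is an ε-\*-isomorphism in the sense of [MV]. By (14), its distance from every linear map is at least $1-\varepsilon/2-4\theta\ge1-\varepsilon$. ∎

## References

[AFT] V. Alekseev, I. Farah, A. Thom, *Ulam stability for classes of nuclear C\*-algebras*, arXiv:2606.03757.

[A] W. Arveson, *Notes on extensions of C\*-algebras*, Duke Math. J. 44 (1977).

[BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, AMS, 2008.

[CCKY] F. Cabello Sánchez, J. Castillo, N. Kalton, D. Yost, *Twisted sums with C(K) spaces*, Trans. Amer. Math. Soc. 355 (2003).

[CSSWW] E. Christensen, A. Sinclair, R. Smith, S. White, W. Winter, *Perturbations of nuclear C\*-algebras*, Acta Math. 208 (2012).

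[E] G. Elliott, *A classification of certain simple C\*-algebras*, in Quantum and Non-Commutative Analysis, Kluwer, 1993.

[F] I. Farah, *All automorphisms of the Calkin algebra are inner*, Ann. of Math. 173 (2011).

[FH] I. Farah, B. Hart, *Countable saturation of corona algebras*, C. R. Math. Acad. Sci. Soc. R. Can. 35 (2013).

[G] K. Goodearl, *Notes on a class of simple C\*-algebras with real rank zero*, Publ. Mat. 36 (1992).

[H] U. Haagerup, *All nuclear C\*-algebras are amenable*, Invent. Math. 74 (1983).

[HKW] I. Hirshberg, E. Kirchberg, S. White, *Decomposable approximations of nuclear C\*-algebras*, Adv. Math. 230 (2012).

[J1] B. E. Johnson, *A counterexample in the perturbation theory of C\*-algebras*, Canad. Math. Bull. 25 (1982).

[J2] B. E. Johnson, *Approximately multiplicative maps between Banach algebras*, J. London Math. Soc. 37 (1988).

[MV] P. McKenney, A. Vignati, *Ulam stability for some classes of C\*-algebras*, arXiv:1601.05445.

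[PR] J. Phillips, I. Raeburn, *Perturbations of AF-algebras*, Canad. J. Math. 31 (1979).

[R] J. Roydor, *Ulam stability characterizes nuclearity for C\*-algebras*, arXiv:2612.17058.

[T] M. Takesaki, *Theory of operator algebras III*, Springer, 2003.
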